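\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\X}{{\mathcal X}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Collapsed limits of almost Ricci-flat $4$-manifolds]
{Rigidity and flexibility for collapsed limits of almost Ricci-flat $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a sequence of closed orientable $4$-manifolds, of bounded diameter and Euler characteristic, collapses while the Ricci curvature tends to zero. We show that a three dimensional limit is a flat orbifold. A two dimensional limit is nonnegatively curved, and the four dimensional geometry over its regular part is semiflat K\"ahler. This removes both of the extra assumptions from a theorem of Lott. In the other direction, every convex polyhedral sphere occurs as a limit. The construction shows that the Euler characteristic bound cannot be removed, and that $S^4$ is almost Ricci-flat.
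\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

A closed manifold is called almost Ricci-flat if it has Riemannian metrics for which $\|\Ric\|_\infty \cdot \diam^2$ is arbitrarily small. In dimension four, a noncollapsing sequence of such metrics subconverges to a Ricci-flat orbifold. We are concerned with the limits of collapsing sequences.

Let $\{(M_i,g_i)\}_{i=1}^\infty$ be closed connected orientable Riemannian $4$-manifolds with
\begin{equation} \label{hyp}
\chi(M_i) \le C, \quad \diam(M_i,g_i) \le D, \quad
\|\Ric(M_i,g_i)\|_\infty \rightarrow 0, \quad \vol(M_i,g_i) \rightarrow 0.
\end{equation}
A subsequence has a Gromov-Hausdorff limit $(X,d)$. By the work of Cheeger and Tian \cite{Cheeger-Tian (2006)}, we can assume that the curvature concentrates only over a finite set $S \subset X$. Lott \cite{Lott (2020)} described the limit over $X-S$, along a further subsequence, as a four dimensional Ricci-flat Riemannian groupoid $\X$. Thus $X-S$ is locally the quotient of a Ricci-flat $4$-manifold by local isometries. The relative volumes of the orbits define a function $\sqrt{\det G}$ on each connected component $B$ of $X-S$.

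When $B$ has dimension two or three, \cite[Theorem 1.1]{Lott (2020)} makes two assumptions about the limit:
\begin{itemize}
\item $B$ is parabolic, i.e. subharmonic functions that are bounded above are constant, and
\item $\sqrt{\det G}$ is bounded above.
\end{itemize}
The conclusion in dimension three is that $B$ and $\X$ are flat. The conclusion in dimension two is that $B$ is a boundaryless orbifold of nonnegative curvature and $\X$ is semiflat K\"ahler. Both assumptions concern the behavior near $S$, where the curvature is not controlled. Our first result says that they always hold. It also describes $X$ at the points of $S$.

\begin{theorem} \label{thmA}
Assume (\ref{hyp}), and suppose that $X$ has dimension two or three. Then $X-S$ is a connected parabolic orbifold without boundary, and $\sqrt{\det G}$ is constant.
\begin{enumerate}
\item If $\dim(X)=3$ then $\X$ is flat and all of $X$ is a closed flat orbifold.
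\item If $\dim(X)=2$ then $\X$ is semiflat K\"ahler and $X$ is an Alexandrov surface of nonnegative curvature.
\end{enumerate}
\end{theorem}

Here an orbifold without boundary is allowed to have reflector points.

In part (1), the points of $S$ turn out to be orbifold points. One might expect that in part (2) the cone angles are similarly quantized, as they are for limits of Ricci-flat $K3$ surfaces. This is false, even when the manifold is fixed. By a {\em polyhedral sphere} we mean a $2$-sphere with a metric that is flat apart from finitely many cone points, each of angle less than $2\pi$. There must be at least three cone points.

\begin{theorem} \label{thmB}
Let $\Sigma$ be a polyhedral sphere with $n$ cone points.
\begin{enumerate}
\item There are metrics on the connected sum $\#_{n-1}(S^2 \times S^2)$ that satisfy (\ref{hyp}) and converge to $\Sigma$.
\item If two of the cone angles are $2\pi/p$ and $2\pi/q$, for relatively prime integers $p$ and $q$, then there are also such metrics on $\#_{n-3}(S^2 \times S^2)$.
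\end{enumerate}
\end{theorem}

The empty connected sum is $S^4$. Part (2) applies to the double of a convex $n$-gon that has $\pi/2$ and $\pi/3$ among its angles.

\begin{corollary} \label{corB}
The standard $S^4$, and $\#_l (S^2 \times S^2)$ for each $l \ge 1$, are almost Ricci-flat.
\end{corollary}

After Theorem \ref{thmA}, it is natural to ask whether the Euler characteristic bound can be removed too. It cannot.

\begin{theorem} \label{thmC}
Let $\Sigma$ be the boundary of a convex body in $\R^3$, with its length metric. Then $\Sigma$ and $\Sigma \times S^1$ are Gromov-Hausdorff limits of closed connected orientable $4$-manifolds with $\|\Ric\|_\infty \rightarrow 0$. If $\Sigma$ is the round sphere then neither space is the limit of a sequence satisfying (\ref{hyp}).
\end{theorem}

The statements in \cite{Lott (2020)} about limits of dimension zero or one have no extra assumptions, and we do not change them. In particular, we do not settle the question raised there of whether a nonflat Kasner geometry can occur over an interval.

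Theorem \ref{thmA} rests on an upper bound for $\sqrt{\det G}$ at a point $x$ close to $S$. Volume comparison from a regular point $q$ says that if the orbit over $x$ is large, then the Jacobian of $\exp_q$ at $x$ is small. This Jacobian is symmetric in $q$ and $x$. It cannot be small for all $q$ in a fixed ball, because $\exp_x$ has to cover almost all of that ball.

For Theorem \ref{thmB} we use the Ricci-flat metric of a periodic row of small Schwarzschild black holes. Away from the row, it looks like the product of a two dimensional cone with a flat factor. The cone angle drifts very slowly from $2\pi$ to $0$ as one moves outward, so every angle can be found at some scale.

\subsection{Earlier work}

When the curvature is uniformly bounded, Naber and Tian \cite{Naber-Tian (2018)} showed that the limit is a Ricci-flat orbifold. The use of a maximum principle for the orbit volume comes from their paper and from \cite{Lott (2020)}.

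Sun and Zhang \cite{Sun-Zhang (2024)} classified the collapsed limits of hyperk\"ahler metrics on $K3$, with no assumption on the limit. They obtained a flat $T^3/\Z_2$, a singular special K\"ahler sphere with locally integral monodromy, or an interval. Theorem \ref{thmA} does not require special holonomy, or even an exact Einstein equation. Theorem \ref{thmB} shows that the restriction on cone angles is lost in this generality.

Li and Zhang \cite{Li-Zhang (2026)} recently proved that a complete Ricci-flat $4$-manifold with quadratic curvature decay has a unique asymptotic cone, which is flat. Their limit spaces are noncompact and have one curvature blowup point. In the three dimensional case they too control the orbit length at that point, and they identify the cone by volume rigidity, as we do at the end of Subsection \ref{subsect3.2}.

The idea of producing almost Ricci-flat manifolds by Schwarzschild surgery along short circles is due to Anderson \cite{Anderson (1992)}, who applied it to Ricci-flat manifolds. We use surgery to remove a cone singularity of codimension two. The periodic Schwarzschild solution was found by Myers \cite{Myers (1987)} and by Korotkin and Nicolai \cite{Korotkin-Nicolai (1994)}. Its Riemannian version appears in the work of Khuri, Reiris, Weinstein and Yamada \cite{KRWY (2022)}.

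\subsection{Structure of the paper}

In Section \ref{sect2} we verify the two assumptions of Lott's theorem. Section \ref{sect3} deals with the points of $S$ and completes the proof of Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{sect4}.

\section{The volumes of the orbits} \label{sect2}

In Subsection \ref{subsect2.1} we list the known results that will be used. Subsection \ref{subsect2.2} shows that almost all minimizing geodesics avoid $S$. We bound the orbit volume in Subsection \ref{subsect2.3} and prove parabolicity in Subsection \ref{subsect2.4}.

Throughout Sections \ref{sect2} and \ref{sect3} we assume (\ref{hyp}), and $B$ is a connected component of $X-S$ of dimension $k \in \{2,3\}$.

\subsection{The limit space} \label{subsect2.1}

The space $X$ is a compact geodesic space. By Bishop-Gromov comparison, any ball in $X$ can be covered by a uniformly bounded number of balls of half the radius. With a limit measure, $X$ is an $\operatorname{RCD}(0,4)$ space. Hence it is {\em nonbranching} by Deng's theorem \cite{Deng (2025)}: two unit speed minimizing geodesics that agree on an initial interval of positive length agree as long as both are defined.

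We take the following facts from \cite[Subsections 2.2 and 3.1--3.3]{Lott (2020)}. Over $B$, the groupoid $\X$ has compact isotropy groups and local symmetry algebra $\R^{4-k}$. Let $\partial B$ be the set of orbits with infinite isotropy group; it is empty if $k=3$. Then $B - \partial B$ is a Riemannian orbifold. The principal orbits form an open dense subset $B^\circ \subset B$, which is a smooth manifold. Over $B^\circ$, the Ricci-flat metric has the local form
\begin{equation} \label{ansatz}
\sum_{I,J=1}^{4-k} G_{IJ}\,(dx^I+A^I)(dx^J+A^J) + g_B,
\end{equation}
and the projection to $B^\circ$ is a Riemannian submersion. The function
\[
\rho = \sqrt{\det G}
\]
is globally defined and continuous on $B$, and vanishes on $\partial B$. On $B-\partial B$ it is smooth and positive and, with $F=dA$, it satisfies
\begin{equation} \label{subharm}
\triangle \rho = \tfrac14 |F|^2 \rho \ge 0.
\end{equation}

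We also need the $\epsilon$-regularity theorem in its scale invariant form. There is some $\Lambda<\infty$ so that for $r \in (0,1]$,
\begin{equation} \label{quad}
|\Rm_{\X}| \le \Lambda r^{-2} \quad \text{over } \{x \in X \: : \: d(x,S) \ge r\}.
\end{equation}
Indeed, the integral of $|\Rm|^2$ over balls in $M_i$ that approach $B_{r/2}(x)$ tends to zero. Rescale these balls to have radius one. By \cite[Theorem 0.8 and Remark 8.22]{Cheeger-Tian (2006)}, for each $s<\infty$ there are universal bounds on their $W^{2,s}$-covering geometry near the centers. The limit metric is Ricci-flat, so elliptic regularity in harmonic coordinates gives (\ref{quad}).

\subsection{Geodesics that avoid the blowup points} \label{subsect2.2}

For $x \in X-S$ and $p \in S$, put
\[
E_{x,p} = \{ y \in X \: : \: d(x,p)+d(p,y)=d(x,y) \}, \qquad E_x = \bigcup_{p \in S} E_{x,p}.
\]
If $y \notin E_x$ then no minimizing geodesic from $x$ to $y$ meets $S$.

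\begin{proposition} \label{shadow}
\begin{enumerate}
\item The function $d(x,\cdot)$ embeds $E_{x,p}$ isometrically in $\R$. In particular, $E_x$ has Hausdorff dimension at most one.
\item If $x,y \in B^\circ$ and $y \notin E_x$ then every minimizing geodesic from $x$ to $y$ lies in $B^\circ$.
\item $B = X-S$, and $B^\circ$ is connected.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a minimizing geodesic from $x$ to $p$. Given $y,y' \in E_{x,p}$, it can be continued to a minimizing geodesic ending at $y$, and to one ending at $y'$. Since $X$ is nonbranching, one of these contains the other. This proves (1).

In (2), the geodesic lies in $B$, and we can use the standard argument for isometric actions. Locally the geodesic lifts to a geodesic in the unit space of $\X$ that is perpendicular to the orbits. The isotropy group at an interior point fixes the tangent vector, as otherwise there would be a broken minimizer between two orbits. By the slice theorem, the orbit type is locally constant along the interior of the geodesic. It is principal near $x$, and hence everywhere.

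For any $x \in X-S$, part (1) gives a point of $B-E_x$. A minimizing geodesic from $x$ to this point avoids $S$, so $x \in B$. Finally, any $x,x' \in B^\circ$ can both be joined within $B^\circ$ to a point of $B^\circ - (E_x \cup E_{x'})$.
\end{proof}

\subsection{An upper bound for the orbit volume} \label{subsect2.3}

\begin{proposition} \label{bounded}
The function $\rho$ is bounded above on $B$.
\end{proposition}
\begin{proof}
For a unit speed geodesic $\gamma : [0,L] \rightarrow B^\circ$, let $J(\gamma)$ be the absolute value of the Jacobian determinant of $\exp_{\gamma(0)}$ at $L\gamma'(0)$. We recall the classical identity
\begin{equation} \label{recip}
J(\gamma) = J(\overline{\gamma}),
\end{equation}
where $\overline{\gamma}$ is the reversed geodesic. If $Y$ and $Z$ are Jacobi fields with $Y(0)=0$ and $Z(L)=0$, then the constancy of their Wronskian gives $\langle Y'(0),Z(0) \rangle = - \langle Y(L),Z'(L) \rangle$. This says that the differentials of the two exponential maps are adjoint, which implies (\ref{recip}).

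Fix a small compact ball $Q \subset B^\circ$. We claim that there is some $C_0<\infty$ with
\begin{equation} \label{jac}
\rho(\gamma(L)) \, J(\gamma) \le C_0
\end{equation}
for every minimizing geodesic $\gamma : [0,L] \rightarrow B^\circ$ that starts in $Q$. Choose $t_0>0$ so that for each $q \in Q$, the exponential map of $B^\circ$ at $q$ is defined, and is an embedding, on the ball of radius $2t_0$. For $L \le t_0$ the claim follows from compactness. If $L>t_0$, put
\[
h(t) = \rho(\gamma(t)) \, t^{k-1} J(\gamma|_{[0,t]}).
\]
For $t \in (0,L)$, the point $\gamma(t)$ is not conjugate to $q=\gamma(0)$. A local inverse of $\exp_q$ then defines a smooth function $u = |\exp_q^{-1}|$ near $\gamma(t)$, with $|\nabla u|=1$. Its pullback $\widetilde{u}$ has unit gradient for the metric (\ref{ansatz}), and along $\gamma$,
\[
\triangle \widetilde{u} = \rho^{-1} \operatorname{div}(\rho \nabla u) = (\log h)'.
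\]
As (\ref{ansatz}) is Ricci-flat, the Bochner formula gives $(\log h)'' = - |\operatorname{Hess} \widetilde{u}|^2 \le 0$. By compactness, $h(t_0)$ and $(\log h)'(t_0)$ are bounded independently of $\gamma$. Since $L \le D$, we obtain a uniform upper bound on $h(L)$. This proves (\ref{jac}).

Now let $x \in B^\circ$ be arbitrary. Let $\Omega \subset T_xB^\circ$ be the set of vectors $v$ for which $t \mapsto \exp_x(tv)$, $t \in [0,1]$, is defined in $B^\circ$, is minimizing in $X$ and ends in $Q$. It is a relatively closed subset of the domain of $\exp_x$, and lies in the ball of radius $D$. By Proposition \ref{shadow}, $\exp_x(\Omega)$ contains $Q-E_x$, which has full measure in $Q$. By (\ref{recip}) and (\ref{jac}), the Jacobian of $\exp_x$ is at most $C_0/\rho(x)$ on $\Omega$. The area formula gives
\[
\vol(Q) \le \frac{C_0}{\rho(x)} \, \omega_k D^k,
\]
where $\omega_k$ is the volume of the unit ball in $\R^k$. This bounds $\rho$ on $B^\circ$, and by continuity on $B$.
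\end{proof}

\subsection{Parabolicity} \label{subsect2.4}

\begin{proposition} \label{cutoff}
There are compactly supported Lipschitz functions $\psi_\delta : B \rightarrow [0,1]$ so that as $\delta \rightarrow 0$, we have $\psi_\delta \rightarrow 1$ pointwise and $\int_{B^\circ} |\nabla \psi_\delta|^2 \rightarrow 0$.
\end{proposition}
\begin{proof}
If $S$ is empty, take $\psi_\delta=1$. Otherwise, for $r \le 1$ put
\[
A_r = \{x \in B^\circ \: : \: r \le d(x,S) \le 2r\}.
\]
Let $x \in A_r$. By Proposition \ref{shadow}, almost every point of $B_{r/2}(x) \cap B^\circ$ is joined to $x$ by a minimizing geodesic in $B^\circ$. By (\ref{quad}) and O'Neill's formula, the sectional curvatures of $B^\circ$ along these geodesics are at least $-4\Lambda r^{-2}$. Jacobian comparison gives $\vol(B_{r/2}(x) \cap B^\circ) \le C_1 r^k$. A uniformly bounded number of such balls cover $A_r$, so
\[
\vol(A_r) \le C_2 r^k \le C_2 r^2.
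\]
Let $\psi_\delta$ be zero where $d(\cdot,S) \le \delta^2$, be one where $d(\cdot,S) \ge \delta$, and be affine in $\log d(\cdot,S)$ in between. Each of the $O(|\log \delta|)$ dyadic annuli in the transition region contributes $O(|\log \delta|^{-2})$ to the integral.
\end{proof}

\begin{proposition} \label{parabolic}
The function $\rho$ is constant, $\partial B$ is empty and $B$ is parabolic.
\end{proposition}
\begin{proof}
Let $f \ge 0$ be a bounded locally Lipschitz function on $B$ that vanishes near $\partial B$ and is weakly subharmonic on $B - \partial B$. Using $\psi_\delta^2 f$ as a test function on this orbifold gives
\[
\int_{B^\circ} \psi_\delta^2 \, |\nabla f|^2 \le 4 \, (\sup f)^2 \int_{B^\circ} |\nabla \psi_\delta|^2.
\]
Taking $\delta \rightarrow 0$ shows that $f$ is constant.

By (\ref{subharm}) and Proposition \ref{bounded}, this applies to $f = \max(\rho-c,0)$ for every $c>0$. Hence $\rho$ is a positive constant. As it vanishes on $\partial B$, the latter is empty. If now $u$ is any subharmonic function on $B$ that is bounded above, then $\max(u-c,0)$ is constant for every $c \in \R$. Thus $u$ is constant.
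\end{proof}

Both assumptions of \cite[Theorem 1.1]{Lott (2020)} have been verified, so its conclusions hold.

\begin{corollary} \label{regular}
If $k=3$ then $B$ and $\X$ are flat. If $k=2$ then $B$ has nonnegative curvature and $\X$ is semiflat K\"ahler.
\end{corollary}

\section{The curvature blowup points} \label{sect3}

In this section we pass from $B = X-S$ to $X$. Subsection \ref{subsect3.1} shows that $X$ has nonnegative curvature. Subsection \ref{subsect3.2} shows that when $k=3$, the points of $S$ are flat orbifold points. Together with Section \ref{sect2}, this proves Theorem \ref{thmA}.

\subsection{Nonnegative curvature} \label{subsect3.1}

The next proposition is closely related to the globalization theorems for incomplete spaces in \cite{Li (2015)}. In our setting there is a short direct proof.

\begin{proposition} \label{alex}
$X$ is an Alexandrov space of nonnegative curvature.
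\end{proposition}
\begin{proof}
We must show that for each $x \in X$ and each unit speed minimizing geodesic $\sigma$, the function $f(t) = d(x,\sigma(t))^2-t^2$ is concave.

Suppose first that $x \in B^\circ$ and that $\sigma$ lies in $B^\circ - \{x\}$. Near a point $y \in B^\circ - \{x\}$, the function $d(x,\cdot)$ is the minimum of the functions $d(x,z)+d(z,\cdot)$, where $z$ runs over a small sphere around $y$. These have uniformly bounded Hessians. Hence $f$ is locally semiconcave. It therefore has a second order expansion almost everywhere, and it suffices to prove that $f'' \le 0$ almost everywhere.

If $\sigma(t) \notin E_x$ then a minimizing geodesic from $x$ to $\sigma(t)$ lies in $B^\circ$. There the sectional curvature is nonnegative, by Corollary \ref{regular}. The second variation formula gives $f''(t) \le 0$, provided that the expansion exists at $t$. It remains to consider the sets $T_p = \sigma^{-1}(E_{x,p})$. By Proposition \ref{shadow}(1), the map $t \mapsto d(x,\sigma(t))$ is isometric on $T_p$, so it has the form $c \pm t$ there. Thus $f$ agrees on $T_p$ with an affine function. It follows that $f''=0$ at each nonisolated point of $T_p$ where the expansion exists. Hence $f$ is concave.

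Now let $x$ and $\sigma$ be arbitrary. As $X$ is nonbranching, a segment in the interior of $\sigma$ is the only minimizing geodesic between its endpoints. Approximate these endpoints by points $y_j \in B^\circ$ and $z_j \in B^\circ - E_{y_j}$. Minimizing geodesics from $y_j$ to $z_j$ lie in $B^\circ$ and converge to the segment. Approximate $x$ by points of $B^\circ$ that are not on these geodesics. Concavity passes to the limit.
\end{proof}

\subsection{Three dimensional limit space} \label{subsect3.2}

\begin{proposition} \label{removable}
If $k=3$ then each $p \in S$ has a neighborhood that is isometric to a neighborhood of the vertex in $\R^3/\Gamma$, for some finite group $\Gamma \subset \OO(3)$.
\end{proposition}
\begin{proof}
Take $r_j \rightarrow 0$. By Proposition \ref{alex} and \cite{BGP (1992)}, the spaces $X_j = (X,r_j^{-1}d,p)$ converge without collapse to the tangent cone $(Y,o)$, a metric cone with connected link.

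We first identify $Y$. Suppose that $y_j \in X_j$ converges to $y \neq o$. A ball of fixed radius around $y_j$ lies in a flat orbifold. Using the exponential map, a smaller ball is the quotient of a Euclidean ball by a pseudogroup of Euclidean isometries. The lower volume bound gives an upper bound on the number of its elements. After passing to a subsequence, the elements whose displacement of the origin tends to zero form a finite group, while the others move the origin by a definite amount. After passing to a further subsequence, these finite groups are conjugate to a fixed subgroup of $\OO(3)$, by isometries that tend to the identity. Thus $Y-\{o\}$ is a flat orbifold. Patching the charts as in the orbifold Cheeger-Gromov theorem \cite{Fukaya (1986)}, the convergence is smooth, in the orbifold sense, on compact subsets of $Y-\{o\}$. The link of $Y$ is a closed connected $2$-orbifold of constant curvature one. Hence $Y=\R^3/\Gamma$ for a finite group $\Gamma \subset \OO(3)$.

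Smooth convergence gives $\Gamma$-invariant flat metrics on the shell $\{\frac14<|z|<4\} \subset \R^3$ that tend to the Euclidean metric. The shell is simply connected, so these metrics have developing maps to $\R^3$, which we can take to approach the identity on compact subsets. The developing maps are equivariant with respect to homomorphisms from $\Gamma$ to the Euclidean group that approach the inclusion. Since $\Gamma$ is finite, for large $j$ such a homomorphism is conjugate to the inclusion by an isometry close to the identity. It follows that for large $j$, the space $X_j$ contains a copy of the Riemannian orbifold
\[
A = \{ \tfrac12 < |z| < 2 \}/\Gamma.
\]
On this copy the distance from $p$ is close to $|z|$, and the copy contains all points whose distance from $p$ lies in $[\frac34,\frac32]$.

Fix such a $j$. Glue $B_1(p) \cup A \subset X_j$ to $\{|z|>\frac12\}/\Gamma$ along $A$. The result is a complete length space $X'$ that locally has nonnegative curvature. By the globalization theorem \cite{BGP (1992)}, it is an Alexandrov space of nonnegative curvature. In $X'$, the nonincreasing function $r^{-3}\vol(B_r(p))$ tends to $\omega_3/|\Gamma|$ both as $r \rightarrow 0$ and as $r \rightarrow \infty$. Hence it is constant. Equality in the Bishop-Gromov inequality implies that $X'$ is a metric cone with vertex $p$; see \cite{DePhilippis-Gigli (2016)}, which applies to Alexandrov spaces by \cite{Petrunin (2011)}. Therefore $X'$ is isometric to its tangent cone $\R^3/\Gamma$ at $p$. As $X'$ and $X_j$ agree near $p$, the proposition follows.
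\end{proof}

\section{Collapsing to a polyhedral sphere} \label{sect4}

In Subsection \ref{subsect4.1} we describe the periodic Schwarzschild metrics, with estimates that are uniform as the mass goes to zero. In Subsection \ref{subsect4.2} we find the scale at which they approximate a cone of a given angle. The gluing is done in Subsection \ref{subsect4.3}, and the resulting manifold is identified in Subsection \ref{subsect4.4}. This proves Theorem \ref{thmB}. Subsection \ref{subsect4.5} has the proof of Theorem \ref{thmC}.

\subsection{Periodic Schwarzschild metrics} \label{subsect4.1}

The metrics in this subsection are those of \cite{KRWY (2022),Korotkin-Nicolai (1994),Myers (1987)}. Let $(r,\phi,y)$ be cylindrical coordinates on $\R^3$. We use Weyl's classical ansatz: if $U(r,y)$ is an axisymmetric harmonic function and
\begin{equation} \label{Veq}
dV = r(U_r^2-U_y^2)\,dr + 2rU_rU_y\,dy,
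\end{equation}
then the metric
\begin{equation} \label{weyl}
g = e^{2U}d\tau^2 + e^{2V-2U}(dr^2+dy^2) + e^{-2U}r^2d\phi^2
\end{equation}
is Ricci-flat. The right-hand side of (\ref{Veq}) is closed because $U$ is harmonic.

Let $\alpha \in (0,\frac12]$ and put $a=\alpha/2$. The Riemannian Schwarzschild metric of mass $a$ corresponds to
\[
U_0(r,y) = -\frac12 \int_{-a}^{a} \frac{ds}{\sqrt{r^2+(y-s)^2}},
\]
along with the solution $V_0$ of (\ref{Veq}) that vanishes on the axis outside of $[-a,a]$. Put
\begin{equation} \label{sum}
U = U_0+w, \qquad w(r,y) = b + \sum_{j \in \Z - \{0\}} \left( U_0(r,y-j)+\frac{a}{|j|} \right).
\end{equation}
Then $U$ is harmonic away from the rods $\{r=0, \, |y-j| \le a\}$, and it is even and $1$-periodic in $y$. We choose the constant $b$ so that its Fourier series is
\begin{equation} \label{fourier}
U = \alpha \log r - \sum_{l=1}^\infty \frac{2\sin(\pi l \alpha)}{\pi l} \, K_0(2\pi l r) \cos(2\pi l y),
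\end{equation}
where $K_0$ is the modified Bessel function. Let $V$ be the solution of (\ref{Veq}) with $V(0,\frac12)=0$. Since $V_y$ is odd and periodic in $y$, the function $V$ is $1$-periodic. It vanishes on the axis between the rods, so (\ref{weyl}) is smooth there. Put
\[
w_0 = w(0,a) = w(0,-a), \qquad P = 4\pi\alpha \, e^{-2w_0}.
\]

\begin{proposition} \label{mkn}
Give $\tau$ the period $P$.
\begin{enumerate}
\item After adding a $2$-sphere for each rod, (\ref{weyl}) extends to a smooth Ricci-flat metric on a manifold $N_\alpha$.
\item There is a constant $c$ so that for $r \ge 1$, the functions
\[
\widehat{U} = U-\alpha\log r, \qquad \widehat{V} = V-\alpha^2\log r-c
\]
and each of their derivatives are $O(e^{-r})$, uniformly in $\alpha$.
\item The numbers $c$ and $w_0$ are continuous in $\alpha$, with $c=O(\alpha^2)$ and $w_0=O(\alpha)$.
\end{enumerate}
\end{proposition}
\begin{proof}
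Part (1) is the regularity of a distorted black hole, as in \cite{Geroch-Hartle (1982)}. We give the computation since we need the value of $P$. By periodicity, it is enough to consider the central rod. Near it, $w$ is harmonic and axisymmetric, so $w=W(r^2,y)$ for an analytic function $W$. Introduce coordinates $\lambda \ge 1$ and $\mu \in [-1,1]$ by
\[
r^2=a^2(\lambda^2-1)(1-\mu^2), \qquad y=a\lambda\mu.
\]
Then $e^{2U_0}=\frac{\lambda-1}{\lambda+1}$. With $v=V-V_0$, the metric is
\begin{equation} \label{prolate}
e^{2w}\,\frac{\lambda-1}{\lambda+1}\,d\tau^2 + a^2(\lambda+1)^2e^{-2w}
\left( e^{2v} \left( \frac{d\lambda^2}{\lambda^2-1}+\frac{d\mu^2}{1-\mu^2} \right) + (1-\mu^2)\,d\phi^2 \right).
\end{equation}
Writing $W_1$ and $W_2$ for the partial derivatives of $W$, equation (\ref{Veq}) becomes
\[
dv = 4a^2(1-\mu^2)W_1\,d\lambda + 2aW_2\,d\mu + \left( 2r^2W_1^2-\tfrac12W_2^2 \right) d(r^2) + 4r^2W_1W_2\,dy.
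\]
Thus $v$ is analytic in $(\lambda,\mu)$. It vanishes when $\mu=\pm1$. Along $\lambda=1$ we have $dv=2\,dw$, so $v=2w-2w_0$ there. Consequently,
\[
\frac{e^{2v}-1}{1-\mu^2} \qquad \text{and} \qquad \frac{e^{2v-4w}-e^{-4w_0}}{\lambda-1}
\]
are smooth functions of $(\lambda,\mu)$. Up to smooth multiples of $d\lambda^2$ and $d\mu^2$, the metric (\ref{prolate}) therefore equals
\[
e^{2w} \left( \frac{\lambda-1}{\lambda+1}\,d\tau^2 + a^2e^{-4w_0}\,\frac{\lambda+1}{\lambda-1}\,d\lambda^2 \right) + a^2(\lambda+1)^2e^{-2w}g_{S^2}.
\]
Regard $(\sqrt{\lambda-1},2\pi\tau/P)$ as polar coordinates on a disk $D^2$. Since $P=8\pi a e^{-2w_0}$, the last expression is a smooth metric on $D^2 \times S^2$. The functions $\lambda$ and $\mu$ are smooth on $D^2 \times S^2$, with differentials that vanish on $\{\lambda=1\}$ and $\{\mu = \pm 1\}$, respectively. This proves (1).

By (\ref{fourier}), for $r \ge 1$ the function $\widehat{U}$ and each of its derivatives are $O(\alpha e^{-2r})$. Then (\ref{Veq}) gives (2). On the line $y=\frac12$ we have $U_y=0$, so
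\[
c = \int_0^1 rU_r(r,\tfrac12)^2\,dr + \int_1^\infty \left( rU_r(r,\tfrac12)^2-\frac{\alpha^2}{r} \right) dr.
\]
This line has distance at least $\frac14$ from the rods, so (\ref{sum}) gives $U_r(r,\frac12)=O(\alpha)$ for $r \le 1$. Hence $c=O(\alpha^2)$. The series in (\ref{sum}) is $O(\alpha)$ on $\{r \le 1, \, |y| \le \frac12\}$. Evaluating at $r=1$ shows that $b=O(\alpha)$, and so $w_0=O(\alpha)$. Continuity in $\alpha$ follows from the same formulas.
\end{proof}

For any $\sigma \in \R$, the isometry $(\tau,y) \mapsto (\tau+\sigma,y+1)$ generates a free and proper $\Z$-action on $N_\alpha$. Let $N_{\alpha,\sigma}$ be the quotient.

\begin{remark} \label{surgery}
Let $T$ be the quotient of the $(\tau,y)$-plane by the lattice generated by $(P,0)$ and $(\sigma,1)$. For $\lambda_0$ slightly greater than one, the set $\{\lambda \le \lambda_0\} \subset \R^3$ is a solid ellipsoid around the central rod. One obtains $N_{\alpha,\sigma}$ from $\R^2 \times T$ by removing the product of this ellipsoid with the $\tau$-circle, and inserting $D^2 \times S^2$. That is, $N_{\alpha,\sigma}$ is the result of surgery along a $\tau$-circle in $\{0\} \times T$, with a translation invariant framing.
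\end{remark}

\subsection{Conical regions} \label{subsect4.2}

Fix $\theta \in (0,1)$. Define $R=R(\alpha)$ by $e^cR^{\alpha^2}=\theta^{-1}$. By Proposition \ref{mkn},
\begin{equation} \label{logR}
\log R = \alpha^{-2}\log(1/\theta)+O(1).
\end{equation}
Put
\[
\widehat{g}=\theta^2R^{2\alpha-2}g, \qquad t=\frac{r}{R}, \qquad \xi^1=\theta R^{2\alpha-1}\tau, \qquad \xi^2=\frac{y}{R}.
\]
On $N_{\alpha,\sigma}$, the coordinate $\xi = (\xi^1,\xi^2)$ is defined modulo the lattice generated by
\begin{equation} \label{lattice}
(\ell_1,0) \text{ and } (\sigma',\ell_2), \qquad \text{where } \ell_1=\theta PR^{2\alpha-1} \text{ and } \ell_2=R^{-1}.
\end{equation}
Here $\sigma' = \theta R^{2\alpha-1}\sigma$ can be any real number.

\begin{proposition} \label{cone}
As $\alpha \rightarrow 0$, we have $\ell_1 \rightarrow 0$, $\ell_2 \rightarrow 0$ and $\ell_1/\ell_2 \rightarrow \infty$. For each $t_0 \in (0,1)$, the difference between $\widehat{g}$ and the flat metric
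\begin{equation} \label{flatcone}
dt^2+\theta^2t^2d\phi^2+(d\xi^1)^2+(d\xi^2)^2
\end{equation}
tends to zero uniformly on $\{t_0 \le t \le 3\}$, along with all derivatives.
\end{proposition}
\begin{proof}
By (\ref{logR}) and Proposition \ref{mkn}(3), both $\ell_1$ and $\ell_2$ tend to zero, while
\[
\ell_1/\ell_2 = \theta PR^{2\alpha} = 4\pi\theta\alpha \cdot \theta^{-2/\alpha} \cdot e^{O(\alpha)} \rightarrow \infty.
\]
Substituting into (\ref{weyl}) gives
\[
\widehat{g} = e^{2\widehat{U}}t^{2\alpha}(d\xi^1)^2 + e^{2\widehat{V}-2\widehat{U}}t^{2\alpha^2-2\alpha} \left( dt^2+(d\xi^2)^2 \right) + e^{-2\widehat{U}}\theta^2t^{2-2\alpha}d\phi^2.
\]
For $t \ge t_0$, the derivatives of $\widehat{U}$ and $\widehat{V}$ of order $l$ in $(t,\xi^2)$ are $O(R^le^{-Rt_0})$. These tend to zero.
\end{proof}

\subsection{The gluing} \label{subsect4.3}

We treat the two parts of Theorem \ref{thmB} together. In part (1), put $p=q=1$ and let $z_1,\ldots,z_m$ be all of the cone points, so $m=n$. In part (2), let $z_1,\ldots,z_m$ be the cone points other than the two given ones, so $m=n-2 \ge 1$. Let $2\pi\theta_j$ be the angle at $z_j$. After rescaling $\Sigma$, we can assume that the disks $D_j$ of radius $3$ around the $z_j$'s have disjoint closures, which contain no other cone points, and that the metric on $D_j$ is $dt^2+\theta_j^2t^2d\phi^2$.

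Use the polar coordinates $(t,\phi)$ to define a smooth structure at $z_j$. In part (2), regard the two remaining cone points as orbifold points. Then $\Sigma$ is diffeomorphic, as an orbifold, to the quotient of $S^3$ by the circle action with weights $p$ and $q$. Thus $T^2=\R^2/\Z^2$ acts locally freely on
\[
M_0 = S^1 \times S^3,
\]
with quotient $\Sigma$. The first circle, with coordinate $x^1$, acts on $S^1$. The second, with coordinate $x^2$, acts on $S^3$. Choose a connection form $\eta$ for $S^3 \rightarrow \Sigma$ that equals $dx^2$ in a trivialization over each $D_j$. Away from the fibers over the $z_j$'s,
\[
g_\epsilon = g_\Sigma + \epsilon^2 \left( (dx^1)^2+\eta^2 \right)
\]
is a smooth metric on $M_0$. It is flat over each $D_j - \{z_j\}$. Elsewhere its curvature tends uniformly to zero with $\epsilon$, as one sees in a flat orbifold chart using the fiber coordinates $\epsilon x^1$ and $\epsilon x^2$.

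Fix $j$ and take $\theta=\theta_j$ in Subsection \ref{subsect4.2}. We want to match the lattice (\ref{lattice}) with $\epsilon\Z^2$. The function $\alpha \mapsto \ell_1\ell_2$ is continuous and positive on $(0,\frac12]$, and tends to zero with $\alpha$. Hence for small $\epsilon$ we can choose $\alpha=\alpha_j(\epsilon)$ with
\[
\ell_1\ell_2=\epsilon^2,
\]
and then $\alpha \rightarrow 0$ as $\epsilon \rightarrow 0$. Let $e_j$ be an even integer nearest to $\sqrt{\ell_1/\ell_2}$, and put $\nu=(1+e_j^2)^{1/2}$. Since $\ell_1/\ell_2 \rightarrow \infty$, we have
\begin{equation} \label{match}
\frac{\ell_1}{\epsilon\nu} \rightarrow 1, \qquad \frac{\ell_2\nu}{\epsilon} \rightarrow 1.
\end{equation}
The vectors $\epsilon(1,e_j)$ and $\epsilon(0,1)$ form a basis of $\epsilon\Z^2$. A rotation takes them to $(\epsilon\nu,0)$ and $(\epsilon e_j/\nu,\epsilon/\nu)$. Follow this rotation by the diagonal matrix whose entries are the two numbers in (\ref{match}). The resulting linear map takes $\epsilon\Z^2$ onto the lattice (\ref{lattice}), for a suitable choice of $\sigma$, and its distance from $\OO(2)$ tends to zero.

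Use this map to identify the part of $M_0$ over $D_j-\{z_j\}$ with $\{0<t<3\} \subset N_{\alpha,\sigma}$. Replace the part of $M_0$ over $D_j$ by $\{t<3\} \subset N_{\alpha,\sigma}$. Doing this for each $j$ gives a closed connected orientable manifold $M_\epsilon$. Let $\beta : [0,3] \rightarrow [0,1]$ be a smooth function that is one on $[0,1]$ and zero on $[2,3]$. Let $h_\epsilon$ be the metric that equals
\[
\beta(t)\,\widehat{g}+(1-\beta(t))\,g_\epsilon
\]
on each inserted piece, and equals $g_\epsilon$ elsewhere.

\begin{proposition} \label{converge}
As $\epsilon \rightarrow 0$, we have $\|\Ric(M_\epsilon,h_\epsilon)\|_\infty \rightarrow 0$, and $(M_\epsilon,h_\epsilon)$ converges to $\Sigma$ in the Gromov-Hausdorff topology.
\end{proposition}
\begin{proof}
The regions $\{t \le 1\}$ are Ricci-flat. Fix $t_0 \in (0,1)$. By Proposition \ref{cone} and (\ref{match}), on $\{t_0 \le t \le 3\}$ the tensor $h_\epsilon-g_\epsilon$ tends to zero in the $C^2$-norm of the flat metric $g_\epsilon$. Outside of the inserted pieces, $h_\epsilon = g_\epsilon$. This proves the first statement.

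Let $K_j$ be the compact region $\{t \le t_0\}$ in the $j$-th piece. It is Ricci-flat, and by (\ref{flatcone}) its boundary has mean curvature $H=(1+o(1))/t_0$ with respect to the outward normal. By the Riccati inequality, an inward normal geodesic cannot minimize the distance to $\partial K_j$ for a time longer than $3/\min H$. So for small $\epsilon$, each point of $K_j$ is within distance $4t_0$ of $\partial K_j$.

On the complement of $\bigcup_j K_j$, the metrics $h_\epsilon$ and $g_\epsilon$ are $(1+o(1))$-biLipschitz. For $g_\epsilon$, the projection to $\Sigma$ is a Riemannian submersion with fibers of diameter $O(\epsilon)$. A minimizing path in $\Sigma$ can be rerouted around the disks of radius $t_0$ at a cost of $O(t_0)$. Hence the distance between two points of the complement exceeds the distance between their projections by at most $O(t_0)+o(1)$.

For the opposite inequality, let $\Sigma'$ be the length space obtained from $\Sigma$ by shrinking each of these disks to a point. This changes distances by $O(t_0)$. The projection extends to a $(1+o(1))$-Lipschitz map $M_\epsilon \rightarrow \Sigma'$ that is constant on each $K_j$. Thus the Gromov-Hausdorff distance from $M_\epsilon$ to $\Sigma$ is $O(t_0)+o(1)$. As $t_0$ was arbitrary, the proposition follows.
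\end{proof}

The diameters are bounded. The volumes tend to zero by Bishop's inequality, since the limit is two dimensional. To finish the proof of Theorem \ref{thmB}, it remains to identify the manifold.

\subsection{The diffeomorphism type} \label{subsect4.4}

\begin{proposition} \label{diffeo}
$M_\epsilon$ is diffeomorphic to $\#_{m-1}(S^2 \times S^2)$.
\end{proposition}
\begin{proof}
By Remark \ref{surgery}, $M_\epsilon$ is obtained from $S^1 \times S^3$ by surgeries along disjoint circles $c_1,\ldots,c_m$. The circle $c_j$ lies in the fiber over $z_j$, has class $(1,e_j)$ there, and has a translation invariant framing.

The circle $c_1$ generates $\pi_1(S^1 \times S^3)$. Homotopic embedded circles in a $4$-manifold are isotopic, so we can take it to be $S^1 \times \{\mathrm{pt}\}$. Its two framings are related by a diffeomorphism of $S^1 \times S^3$, coming from a loop of rotations of $S^3$ that fix the point. Hence the first surgery gives the standard $S^4$. Each later surgery is along a circle in a simply connected manifold, so its effect is to take a connected sum with one of the two $S^2$-bundles over $S^2$ \cite[Section 5.2]{Gompf-Stipsicz (1999)}. The nontrivial bundle is not spin. It therefore suffices to show that $M_\epsilon$ is spin.

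The $T^2$-orbit of an oriented frame is a map from $T^2$ to the frame bundle of $M_0$. A spin structure pulls back under this map to a double cover of $T^2$, and so gives a homomorphism $\kappa : \Z^2 \rightarrow \{\pm1\}$. By connectedness, $\kappa$ does not depend on the frame. The spin structure extends over the $j$-th copy of $D^2 \times S^2$ if and only if $\kappa(1,e_j)=-1$, since rotating a frame once around the center of $D^2$ gives a nontrivial loop of frames. The two spin structures on $S^1 \times S^3$ have opposite values of $\kappa(1,0)$. Choose the one with $\kappa(1,0)=-1$. As each $e_j$ is even, it extends over all of the surgeries.
\end{proof}

\subsection{Unbounded Euler characteristic} \label{subsect4.5}

We now prove Theorem \ref{thmC}. The boundary of a convex body is a Gromov-Hausdorff limit of boundaries of convex polytopes. By a diagonal argument, for the first statement we can assume that $\Sigma$ is a polyhedral sphere. Theorem \ref{thmB} then shows that $\Sigma$ is a limit.

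To obtain $\Sigma \times S^1$, normalize $\Sigma$ as before and let $L$ be the length of the circle. Start from the product $\Sigma \times (\R/\epsilon\Z) \times (\R/L\Z)$. At each cone point, use continuity to choose $\alpha$ with $\ell_1=\epsilon$. Take the quotient of $N_\alpha$ by $y \mapsto y+\lfloor LR \rfloor$. The coordinate $\xi^1$ then has period $\epsilon$, and $\xi^2$ has period $\lfloor LR \rfloor/R$, which tends to $L$. After rescaling $\xi^2$ by a factor $1+o(1)$, we can glue as in Subsection \ref{subsect4.3}. The Ricci curvature again tends to zero.

The proof of Proposition \ref{converge} shows that the limit is $\Sigma \times S^1$, once we know that the natural map to $\Sigma' \times S^1$ is $(1+o(1))$-Lipschitz. On $K_j$, the first component of this map is constant and the second is $\xi^2$. The function $y$ is smooth on $N_\alpha$. It is harmonic, because in (\ref{weyl}) we have $\sqrt{\det g}\,g^{yy}=r$. By the Bochner formula, $|d\xi^2|^2$ is subharmonic on $K_j$. It equals $1+o(1)$ on $\partial K_j$, so the maximum principle gives the required bound.

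Finally, let $\Sigma$ be the round sphere. Since $\Sigma \times S^1$ is not flat, Theorem \ref{thmA}(1) implies that it is not the limit of a sequence satisfying (\ref{hyp}). Suppose that $\Sigma$ were such a limit. By Theorem \ref{thmA}(2), the groupoid $\X$ would be semiflat K\"ahler. The Ricci tensor of $B^\circ$ would then locally be a positive constant times the pullback of the metric of the hyperbolic plane, under the map defined by $G$ \cite[Subsection 3.3]{Lott (2020)}. This would make an open subset of the round sphere homothetic to an open subset of the hyperbolic plane, which is impossible. This proves Theorem \ref{thmC}.

\end{document}
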